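\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\Lb}{\overline{\Lambda}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\pr}{\operatorname{par}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\newtheorem{thm}[lem]{Theorem}

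\begin{document}
\title{Non-vanishing of the special $L$-value for a positive proportion of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a newform of even weight $k$ on $\Gamma_0(N)$. A weak form of Goldfeld's conjecture predicts that $L(f\otimes\chi_D,k/2)\ne0$ for a positive proportion of fundamental discriminants $D$. We prove this under a hypothesis on one $2$-adic representation of $f$, whose main requirement is that the reduction be absolutely irreducible. The weight and the degree of the coefficient field are arbitrary. The proof rests on two results. The first is that Kato's class over a multiquadratic field is an integral multiple of a determinant, with no assumption on $\mu$-invariants. The second is that the Galois cohomology of almost every twist in a suitable family has the least possible dimension.
\end{abstract}

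\section{Introduction}\label{sec:intro}

Let $f$ be a newform of even weight $k$ on $\Gamma_0(N)$, with coefficient field $F$. If $D$ is a fundamental discriminant, let $\chi_D$ denote its quadratic character and $f\otimes\chi_D$ the newform attached to the twist. Put
$$N_f(X)=\#\{D:\ |D|\le X,\ L(f\otimes\chi_D,k/2)\neq0\}.$$
The special value vanishes when the sign of the functional equation is $-1$. Following Goldfeld \cite{Go}, one expects that it almost never vanishes otherwise. In particular, one expects the following (see \cite{OS}).

\begin{conj}[Goldfeld, weak form]\label{conj}
$N_f(X)\gg_f X$ for all large $X$.
\end{conj}

Ono and Skinner \cite{OS} proved $N_f(X)\gg X/\log X$, and Ono \cite{On} gained a power of $\log X$ under a condition modulo $2$. The conjecture was proved for certain forms congruent to Eisenstein series modulo $3$ by James, Kohnen, Vatsal, and Kriz and Li \cite{Ja,Ko,Va,KrL}. For elliptic curves over $\Q$, the full conjecture of Goldfeld is proved in the recent preprint \cite{OA}, which builds on Smith's work \cite{Sm1,Sm2}; see also Burungale and Tian \cite{BT}.

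In Section~\ref{sec:main} we state our main theorem, which establishes Conjecture~\ref{conj} under a hypothesis at one prime of $F$ above $2$. In Section~\ref{sec:kato} we use Kato's Euler system to construct an element $u$ of an integral group ring. A twist has non-zero special value if $u$ does not vanish at its character and its Galois cohomology is one-dimensional. In Section~\ref{sec:coh} we study how often the second condition holds. The two theorems stated in Sections~\ref{sec:main} and~\ref{sec:coh} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:app} contains two character sum estimates and a lower bound for how often the first condition holds. Sections~\ref{sec:kato} and~\ref{sec:coh} do not depend on each other.

The following notation is used throughout. Fix embeddings of $\overline\Q$ in $\mathbf C$ and in $\overline\Q_2$, and let $\lambda$ be the resulting prime of $F$. Let $\OO$ be the ring of integers of $F_\lambda$ and $\F$ its residue field. Let $(\rho,V)$ be the $\lambda$-adic representation of $f$, twisted to have cyclotomic determinant. A stable lattice $T\subset V$ has a perfect alternating pairing $e:T\times T\to\OO(1)$. Let $\rb$ be the representation on $\Tb=T/\lambda T$, and $K$ the field it cuts out. Write $T_d$ and $V_d$ for the twists by $\chi_d$.

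We write $G_w$ for a decomposition group at a place $w$, and $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S$. If $w$ is finite and $\chi$ has finite order, then $H^0(\Q_w,V\otimes\chi)=0$, by purity and local-global compatibility (Deligne, Carayol, Saito). Hence the local $H^2$ vanishes, and the local $H^1$ vanishes for $w\neq2$ and has dimension two for $w=2$.

Call a prime $p\nmid2N$ \emph{acyclic} if its Frobenius fixes no non-zero vector of $\Tb$. A finite module whose composition factors are all $\Tb$ has no local cohomology at such a prime.

\section{Special $L$-values of quadratic twists}\label{sec:main}

We shall work under the following hypothesis.

\medskip\noindent
(*) The prime $\lambda$ is unramified over $2$, the representation $\rb$ is absolutely irreducible, and one of the following holds:
\begin{itemize}
\item[(a)] the image of $\rb$ is dihedral, and for some basis of $V$ the image of $\rho$ contains an open subgroup of $\SL_2(\Z_2)$;
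\item[(b)] for some prime $p$, the order of $\rb(G_p)$ is divisible by $4$.
\end{itemize}
Note that (*) is unchanged by quadratic twists.

\begin{thm}\label{main}
Suppose that (*) holds for some prime $\lambda$ of $F$ above $2$. Then Conjecture~\ref{conj} holds for $f$. More precisely, suppose that $f\otimes\chi_{D_0}$ has sign $+1$, and fix a finite set of places. Then there are $\gg X$ fundamental discriminants $D$ with $|D|\le X$ such that $D/D_0$ is a square at these places and $L(f\otimes\chi_D,k/2)\ne0$.
\end{thm}

The proof is given in Section~\ref{sec:proofs}. With the theorem of Kolyvagin and Logachev \cite{KoL}, it gives the following.

\begin{cor}
If $k=2$ and (*) holds, then a positive proportion of the quadratic twists of the abelian variety attached to $f$ have finite Mordell-Weil group and finite Shafarevich-Tate group.
\end{cor}

We now discuss the hypothesis. The second condition in (a) holds if $f$ has neither complex multiplication nor inner twists \cite{Ri}, and so whenever $N$ is squarefree. Thus the theorem applies to $J_0(23)$, where $F=\Q(\sqrt5)$ and the image of $\rb$ is $S_3$. It also applies, in every weight, to each non-CM form with rational coefficients and mod $2$ image $S_3$.

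Condition (b) holds if $N$ is odd, $a_2(f)\not\equiv0,1\pmod\lambda$, and $\rb$ is ramified at $2$. Indeed, the image of inertia is then a non-zero group of unipotent matrices on which Frobenius acts by a scalar other than $1$.

To our knowledge, a positive proportion was not previously known unconditionally for these forms, outside the cases listed in the introduction. We do not prove Conjecture~\ref{conj} for every $f$. For example, CM forms and forms of level one fail (*). Nor do we obtain the conjectured density $1/2$.

For the rest of the paper we assume (*), so that $\lambda\OO=2\OO$. Put $\cC=H^1(\Gal(K/\Q),\Tb)\subset H^1(\Q,\Tb)$.

\begin{lem}\label{lem:group}
(i) The image of $\rho$ contains a non-trivial scalar and, in some basis, an open subgroup of $\SL_2(\Z_2)$.

(ii) In case (a), $\cC=0$. In case (b), $\dim\cC=1$, and $\Tb=\Tb_0\otimes_{\F_0}\F$ for a subfield $\F_0$, with $\Gal(K/\Q)=\SL(\Tb_0)$.

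(iii) If $\Sigma$ is a large enough finite set of places, then no non-zero class in $H^1(G_\Sigma,\Tb)$ is trivial at all places of $\Sigma$.
\end{lem}

\begin{proof}
By Dickson's classification, the image of $\rb$ is dihedral of twice odd order or is conjugate to $\SL_2(\F_0)$ with $|\F_0|\ge4$. Case (b) forces the latter. Part (i) follows from the open image theorem of Momose and Ribet \cite{Ri}. In case (b) their quaternion algebra is split at $\lambda$, because the image is not prosolvable.

In case (a), a normal subgroup of odd order has no fixed vector, so $\cC=0$. In case (b), $\dim\cC=1$ by \cite{CPS}. The quadratic forms $q$ on $\Tb$ with polar form $e$ form a torsor under $\Tb$. The transvection $x\mapsto x+s\,e(x,v)v$, with $s\ne0$, preserves $q$ only if $s\,q(v)=1$. So this torsor is non-trivial on every subgroup of order $4$. It therefore generates $\cC$, and by (b) it is non-trivial at some place.

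A class outside $\cC$ is non-zero on $G_K$, and hence at some prime split in $K$. For (iii), start with the places dividing $2N\infty$ and add one such prime for each of the finitely many remaining classes.
\end{proof}

Fix a finite set $\Sigma$ that contains the places dividing $2N\infty$ and is large enough for (iii) and for Theorem~\ref{kato} below. A positive squarefree integer $d$ is \emph{admissible} if it is prime to $\Sigma$ and is a square at every place of $\Sigma$.

Given $X$, let $S=\Sigma\cup\{p\le X\}$. Let $\cG$ be the Galois group over $\Q$ of the field generated by the $\sqrt d$, for $d$ admissible with all prime factors at most $X$.

\section{Kato's classes over multiquadratic fields}\label{sec:kato}

In this section we assume that $L(f,k/2)\neq0$.

Let $\Lambda=\OO[[t]]$ be the Iwasawa algebra of the cyclotomic $\Z_2$-extension. If $\Delta$ is a finite abelian quotient of $G_\Q$, then $G_\Q$ acts on $\Lambda[\Delta]$ by the inverse of the tautological character. For an unramified prime $q$, put
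$$P_q=\det(1-\mathrm{Fr}_q\mid T(-1)\otimes\Lambda[\Delta]).$$
For a character $\chi$ of $\Delta$, let $\Lambda_\chi$ be the corresponding power series ring over the integers of $F_\lambda(\chi)$.

\begin{thm}[Kato, Rubin]\label{kato}
If $\Sigma$ is large enough, there are classes $z_m\in H^1(\Q,T\otimes\Lambda[(\Z/m)^\times])$, for $m$ squarefree and prime to $\Sigma$, unramified outside $\Sigma$ and $m$, with the following properties. For $\chi$ primitive of conductor $m$, let $z_\chi$ be the image of $z_m$ over $\Lambda_\chi$, and let $z(\chi)$ be its value at $t=0$.

(i) The class $z_{mq}$ projects to $P_qz_m$.

(ii) If $\chi$ is even and $\chi(2)=1$, then
$$\exp^*(\loc_2z(\chi))=\nu(\chi)\,L(f\otimes\chi,k/2)/\Omega.$$
Here $\Omega$ is a fixed period, and $\nu(\chi)$ is a fixed linear combination of values of $\chi$ at $\Sigma$-units, with $\nu(1)\ne0$.

(iii) Let $S'$ be a finite set containing $\Sigma$ and the primes dividing $m$, and put $H^i=H^i(G_{S'},T\otimes\Lambda_\chi)[1/2]$. If $z_\chi$ is not torsion, then $H^1$ has rank one and $H^2$ is torsion. The characteristic ideal of the everywhere locally trivial part of $H^2$ then divides that of $H^1/\langle z_\chi\rangle$.
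\end{thm}

Parts (i) and (ii) are \cite[Example~13.3, Theorems~6.6 and~9.7]{Ka}, with the auxiliary parameters chosen as in \S\S13.9--13.12 of loc.\ cit. Part (iii) is \cite[Theorems~2.3.2 and~2.3.4, Proposition~2.4.2]{Ru}, whose hypotheses hold by Lemma~\ref{lem:group}(i).

\begin{prop}\label{prop:u}
There is an integer $H$, independent of $X$, and for each $X$ an element $u\in\OO[\cG]$, such that $u(1)\not\equiv0\pmod{2^H}$ and the following holds. If $d\le X$ is admissible, $u(\chi_d)\ne0$ and $\dim H^1(G_S,V_d)=1$, then $z(\chi_d)\ne0$.
\end{prop}

Dividing Kato's class by a determinant over such a group ring is an idea of \cite{OA}, developed in \cite{BT}. The integrality in \cite{BT} comes from the vanishing of a $\mu$-invariant, which they deduce from Ferrero-Washington when $K$ is abelian. We obtain it instead from two auxiliary variables, introduced by patching in the manner of Taylor and Wiles.

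Let $R=\Lambda[\Delta]$, where $\Delta$ is the group of a real abelian $2$-extension ramified only in $S'\setminus\Sigma$. Let $T^+$ be the part of $T$ fixed by complex conjugation, and put
$$C(R)=\operatorname{Cone}\big(R\Gamma(G_{S'},T\otimes R)\oplus(T^+\otimes R)\to R\Gamma(\R,T\otimes R)\big)[-1].$$
Its formation commutes with base change; see \cite{Ne} for such complexes and their duality.

Over $\F$, this complex has cohomology only in degrees $1$ and $2$, and $h^1-h^2=1$. This follows from Poitou-Tate duality and the Euler characteristic formula. Hence $C(R)$ is represented by a minimal complex $\Psi:R^{n+1}\to R^n$. The kernel of $\Psi$ consists of the classes in $H^1(G_{S'},T\otimes R)$ that are trivial at $\infty$. The cokernel surjects onto the sum of the local $H^2$ at the finite places of $S'$. Let $\bb\in\ker\Psi$ be the vector of signed maximal minors.

For finite $w\in\Sigma$, choose $g_i\in G_w$ with $\sum(g_i-1)V(-1)=V(-1)$. Let $\xi_w$ be a $2\times2$ minor, with non-zero augmentation, of the matrix $(g_i-1)_i$ on $T(-1)\otimes\OO[G_\Q^{\rm ab}]$. The group $H^2(\Q_w,T\otimes R)$ is the module of coinvariants of $T(-1)\otimes R$, so $\xi_w$ lies in its Fitting ideal. Put $\xi=\prod\xi_w$ and
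$$\bz=2\xi z_m\in\ker\Psi,$$
where $m$ is the product of the primes in $S'\setminus\Sigma$.

\begin{lem}\label{lem:point}
For every character $\chi$ of $\Delta$, we have $\bz(\chi)\in\Lambda_\chi[1/2]\,\bb(\chi)$.
\end{lem}

\begin{proof}
We may suppose $\bz(\chi)\neq0$. Over the principal ideal domain $\Lambda_\chi[1/2]$, the vector $\bb(\chi)$ is a generator of $H^1$ times a characteristic element of $H^2$. Also $\bz(\chi)=2\xi(\chi)\prod P_q(\chi)\,z_\chi$, where $q$ runs over the divisors of $m$ at which $\chi$ is unramified. At these $q$ the local $H^2$ has characteristic element $P_q(\chi)$, and at the other $q\mid m$ it is zero. Now apply Theorem~\ref{kato}(iii).
\end{proof}

Take $S'=S$. Let $\Lb=\Lambda/2$ and $M=\Tb\otimes\Lb$, and let $M'$ be the same module with the inverse action on $\Lb$. Let $\cX\subset H^1(G_S,M)$ consist of the classes trivial at $\infty$. Let $\cY\subset H^1(G_S,M')$ consist of the classes trivial at all finite places of $S$.

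The Poitou-Tate pairing $\langle\ ,\ \rangle$ identifies $\cY$ with the $\Lb$-dual of $H^2(C(\Lb))$. Let $s$ be its rank. Then $H^1(C(\Lb))$ has rank $s+1$ and maps onto $\cX$ with kernel of rank at most one, so $\cX$ has rank at least $s$. If $\overline\psi$ is an even quadratic character ramified only at acyclic primes, then cup product with $\overline\psi$ maps $\cX$ to $H^2(C(\Lb))$.

\begin{lem}\label{lem:aux}
There are a non-zero non-unit $a\in\Lb$ and a bilinear form $B$ of rank $s$ on $\cX\times\cY$ with the following property. For every $n$ there are even characters $\psi_0,\psi_1:G_\Q\to\Z/2^n$, totally ramified at disjoint pairs of acyclic primes outside $S$ and unramified elsewhere, whose reductions modulo $2$ satisfy
$$\langle x\cup\overline\psi_i,y\rangle\equiv a^iB(x,y)\pmod{t^n}\qquad(i=0,1).$$
\end{lem}

\begin{proof}
Let $K_\infty=K(\mu_{2^\infty})$. For $g,g'\in G_{K_\infty}$, put
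$$B_{g,g'}(x,y)=e(x(g),y(g'))+e(x(g'),y(g)).$$
Choose a central element of $\Gal(K_\infty/\Q)$ that acts on $M$ by a scalar $\gamma\neq1$, and put $a=\gamma+\gamma^{-1}$. Conjugating $g$ by this element multiplies the two terms by $\gamma$ and $\gamma^{-1}$. So the additive group generated by the $B_{g,g'}$ is an $\F_2[a]$-module, and its span over the fraction field of $\Lb$ contains each form $e(x(g),y(g'))$.

By Sah's lemma, restriction to $G_{K_\infty}$ is injective modulo torsion. By absolute irreducibility, the span therefore contains every bilinear form. Since $\F_2[a]$ is infinite, the group contains a form $B$ of rank $s$, and it also contains $aB$. It remains to realize any finite sum $\sum B_{g_j,g_j'}$ modulo $t^n$.

Work modulo $t^n$, with $x$ and $y$ running over finite sets of generators. The class $y\cup x\in H^2(G_S,\Lb/t^n)$ is locally trivial everywhere, so it is the coboundary of a cochain $\epsilon$. Put $c=\prod[g_j,g_j']$. Choose $\sigma\in G_{\Q(\mu_{2^\infty})}$ with $\rb(\sigma)$ of odd order greater than one.

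Take a finite Galois extension through which all these modules and cochains factor. We require that it contain $\mu_{2^{n+3}}$ and $\mu_p$ for all $p\in S$. Choose primes $\ell,\ell'$ with Frobenius elements $\sigma$ and $\sigma c$ in it. Let $\psi$ be the sum of characters of order $2^n$ and conductors $\ell$ and $\ell'$. Then $\psi$ is even, and $\overline\psi$ is trivial at every place of $S$.

If $y$ is the coboundary of $y_w$ on $G_w$, the cochain formula for the Poitou-Tate pairing gives
$$\langle x\cup\overline\psi,y\rangle=\sum_{w\in\{\ell,\ell'\}}\inv_w\big((\epsilon+y_w\cup x)\cup\overline\psi\big)=\sum_{w\in\{\ell,\ell'\}}(\epsilon+y_w\cup x)(\mathrm{Fr}_w).$$
Since $x(c)=y(c)=0$, we have $y_\ell=y_{\ell'}$ and $x(\sigma c)=x(\sigma)$. The sum is therefore $\epsilon(\sigma c)+\epsilon(\sigma)=\epsilon(c)=\sum B_{g_j,g_j'}(x,y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:u}]
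Let $\Psi,\bb,\bz$ belong to $R=\Lambda[\cG]$ and $S$. For each $n$, form the corresponding objects for $\Delta=\cG\times(\Z/2^n)^2$, using the characters of Lemma~\ref{lem:aux}. They are defined over $R[[Y_0,Y_1]]/((1+Y_i)^{2^n}-1)_i$.

The new primes are acyclic. So we may choose bases in which, at $Y_0=Y_1=0$, the matrix becomes $\Psi$ and the class becomes a unit multiple of $\bz$. Lift the entries to the compact ring $R[[Y_0,Y_1]]$ and pass to a convergent subsequence. We obtain $\Psi_\infty$, its minors $\bb_\infty$, and $\bz_\infty\in\ker\Psi_\infty$.

Reduce modulo $2$ and the augmentation ideal of $\cG$. The coefficient of $Y_i$ in $\Psi_\infty$ induces a map from the kernel to the cokernel of the reduction of $\Psi$. This map is the limit of the cup products with $\overline\psi_i$, namely $a^iB$. Hence
\begin{equation}\label{lead}
\overline\bb_\infty=(Y_0+aY_1)^s\,\bb_1+(\text{terms of higher degree in }Y_0,Y_1),\qquad \bb_1\ne0 .
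\end{equation}
Fix a character $\chi$ of $\cG$. Since $\bb_\infty(\chi)\neq0$, we can write $\beta\,\bz_\infty(\chi)=\alpha\,\bb_\infty(\chi)$ with $\alpha,\beta$ coprime in $\OO[[t,Y_0,Y_1]]$.

\medskip\noindent\emph{Claim:} $\beta$ is a unit.

\medskip\noindent
Suppose not. As $\beta$ divides every entry of $\bb_\infty(\chi)$, the lowest form of $\overline\beta$ is $c\,(Y_0+aY_1)^{s'}$ with $c\in\Lb$. Moreover $ca^{s'}$ is a non-zero non-unit.

For an even integer $h>0$, substitute $Y_1=Y$ and $Y_0=(1+Y)^h-1$. Then $\overline\beta$ becomes $ca^{s'}Y^{s'}+O(Y^{s'+1})$. So the image of $\beta$ in $\OO[[t,Y]]$ has an irreducible factor $\beta_h$ with reduction $c'Y^i+O(Y^{i+1})$, where $c'$ is a non-zero non-unit.

Let $\zeta$ be a root of unity of large $2$-power order, and put $Y=\zeta-1$. The series $\beta_h/(\zeta-1)^i$ reduces to $c'$, so it has a zero in the open unit disc. By (\ref{lead}), $\bb_\infty(\chi)$ stays non-zero under this specialization. The multipliers given by Lemma~\ref{lem:point} along our subsequence therefore have bounded denominators. By compactness, the specialization of $\bz_\infty(\chi)$ is a multiple of that of $\bb_\infty(\chi)$ after inverting $2$. Hence $\alpha$ vanishes at the zero just found.

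There are infinitely many $\zeta$, and coprime elements of $\OO[[t,Y]]$ have only finitely many common zeros. So $\beta_h$ divides the image of $\alpha$. The height two prime generated by $Y_0+1-(1+Y_1)^h$ and $\beta_h$ is thus one of the finitely many minimal primes of $(\alpha,\beta)$. Two values $h>h'$ give the same prime, and then $\beta_h$ divides $(1+Y)^{h-h'}-1$. This is impossible because $c'$ is not a unit, and the claim follows.

\medskip
Thus $\bz_\infty=u_\infty\bb_\infty$ with $u_\infty\in R[[Y_0,Y_1]][1/2]$. By (\ref{lead}), some entry of $\bb_\infty$ is not a zero divisor modulo $2$, so $u_\infty$ is integral. Setting $Y_0=Y_1=t=0$ and absorbing a unit, we get $\bz=u\bb$ over $\OO[\cG]$.

If $\dim H^1(G_S,V_d)=1$, then $\bb(\chi_d)\neq0$. Since $\bz(\chi_d)$ is a multiple of $z(\chi_d)$, this gives the last assertion of the proposition.

Finally, the entries of $\bb(1)$ are divisible by $\prod_{q\in S\setminus\Sigma}P_q(1)$, because the cokernel surjects onto the local $H^2$. On the other hand, $\bz(1)$ is this non-zero product times $2\xi(1)z(1)$. The last class is non-zero by Theorem~\ref{kato}(ii). It lies in $H^1(G_S,T)=H^1(G_\Sigma,T)$, which does not depend on $X$. So the valuation of $u(1)$ is bounded independently of $X$.
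\end{proof}

The next proposition takes the place of a parity theorem. Its proof is a tame version of the formula of Perrin-Riou and Rubin for the derivative of an Euler system, combined with the functional equation of the Mazur-Tate elements \cite{MT}.

\begin{prop}\label{prop:par}
If $d$ is admissible and $z(\chi_d)\neq0$, then $L(f\otimes\chi_d,k/2)\ne0$.
\end{prop}

\begin{proof}
Put $z=z(\chi_d)$ and suppose that the special value is zero. Then $\loc_2z\in H^1_f(\Q_2,V)$. Below, ``fixed'' means independent of $n$ and $\ell$.

Let $E=\Q(\mu_{2^\infty},2^{1/2^\infty})$. The second derived subgroup of an open subgroup of $\SL_2(\Z_2)$ is open. So some $g\in G_E$ acts on $V_d$ as a non-trivial unipotent.

The restriction of $z$ to $\Q(T_d)$ is non-zero, because the image of Galois contains a non-trivial scalar. It stays non-zero over $E(T_d)$, since $\Gal(E(T_d)/\Q(T_d))\subset\Z_2(1)$. Its values there span $V_d$. After multiplying $g$ by an element of $G_{E(T_d)}$, we may therefore assume that
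$$\varepsilon=e\big((g^{-1}-1)z(g),z(g)\big)\neq0 .$$

Given $n$, choose a prime $\ell$ whose Frobenius agrees with $g$ on $T_d/2^n$, on $z$ modulo $2^n$, and on $\Q(\mu_{2^{n+1}},2^{1/2^n})$. Let $\Delta=\langle h\rangle$ be the group of the subfield of degree $2^n$ of $\Q(\mu_\ell)$. This field is real and $2$ splits in it.

Let $\kappa\in H^1(\Q,T_d/2^n)$ be the Kolyvagin derivative at $\ell$. By \cite[Theorem~4.5.4]{Ru}, its value on a generator of inertia at $\ell$ is $(g^{-1}-1)z(g)$, up to a unit. So $\inv_\ell(\kappa\cup z)$ is a unit multiple of $\varepsilon$. The invariants at places other than $2$ and $\ell$ are killed by a fixed power of $2$. We show that the same is true at $2$. Global reciprocity then gives a contradiction for large $n$.

The Euler system class of level $\ell$ localizes to $H^1(\Q_2,T)\otimes\OO[\Delta]$. Pair it with $\loc_2z$ to get $\Theta\in\OO[\Delta]$. Then $\inv_2(\kappa\cup z)=\pm\partial\Theta$, where $\partial:\OO[\Delta]\to\OO/2^n$ sends $h^i$ to $i$. Pairing with $\loc_2z$ is a fixed multiple of $\exp^*$, so $\Theta(1)=0$.

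Modular symbols give $\theta\in\OO[\Delta]$ with $\theta(1)=0$, whose value at $\psi\neq1$ is a fixed multiple of $\mathfrak g(\overline\psi)L(f\otimes\chi_d\psi,k/2)$. Here $\mathfrak g$ is the Gauss sum. The sign of $f\otimes\chi_d$ is $\chi_d(-N)=+1$. So $\theta$ equals a group element times its image under inversion, and hence $2\partial\theta=0$.

Since $2$ splits, the $\mathfrak g(\overline\psi)$ are the values of an element $\mathfrak G\in\Z_2[\Delta]$ of augmentation $-1$. Theorem~\ref{kato}(ii) gives $c\,\mathfrak G\Theta\in\theta\,\OO[\Delta]$ for a fixed $c\ne0$. Applying $\partial$ gives $2c\,\partial\Theta=0$, as required.
\end{proof}

\section{Galois cohomology of quadratic twists}\label{sec:coh}

\begin{thm}\label{thm:coh}
For all but $o(X)$ admissible $d\le X$, we have $\dim H^1(G_S,V_d)=1$.
\end{thm}

We prove this in Section~\ref{sec:proofs} and assemble the ingredients here. For elliptic curves, the corresponding statement about Selmer coranks is Smith's \cite{Sm1}. See \cite{BFM} for $2$-Selmer groups in the presence of extra endomorphisms.

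We take from Smith the principle that an alternating sum of Cassels-Tate pairings over a cube of twists is a bilinear symbol. In place of his combinatorics we use Gowers' box inequality, applied to Fox derivatives of Frobenius elements. The latter are familiar from the work of Koch and Morishita.

Put $\cL=\log X$, $r=\log\cL$ and $J=\lfloor\sqrt r\rfloor$, so that $2^J=\cL^{o(1)}$. A quantity is \emph{negligible} if it is $O(\exp(-\cL^c))$ for a fixed $c>0$. Let $N'$ be $8$ times the product of the odd primes of $\Sigma$. Let $K'=K(\mu_{N'})$ and $c_0=1/(2[K':\Q])$. Fix $0<\delta<1/40$ with $|\F|^{8\delta}(2/3)^{c_0}<1$.

Cut the range above $y_0=\exp(\cL^{\delta/2})$ into intervals $(y,(1+r^{-2})y]$. A \emph{cell} is either a single prime $p\le y_0$ outside $\Sigma$, or the set of primes in one interval with a given Frobenius class in $K'$. A cell of the second kind has at least $2y/\cL^2$ elements when $y\le X$. We call it
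\begin{itemize}
\item a \emph{cube cell} if its primes are acyclic and $y\le\exp(\cL^\delta)$;
\item \emph{large} if $y\ge\exp(\cL^{3\delta})$;
\item a \emph{test cell} if its primes split in $K'$ and $y\geq\exp(\cL^{10\delta})$.
\end{itemize}

A \emph{box} is the set of products $d=\prod p_s$, with one prime from each of some cells $s$, no two in the same interval. It is \emph{good} if it consists of admissible integers $d\le X$ and has at most $2r$ cells, at most $4\delta r$ cells that are not large, at least $J$ cube cells, and at least $c_0r$ test cells.

Good boxes cover all but $o(X)$ admissible $d\le X$. Indeed, the conditions on the numbers of cells follow from the Tur\'an-Kubilius inequality. Only $O(X/r^2)$ integers have two prime factors in one interval, and boxes that cross $X$ account for $O(X/r)$ integers. We fix a good box, with the uniform probability measure.

Fix a representative of each conjugacy class of $\Gal(K'/\Q)$. For $p\in S\setminus\Sigma$, choose $G_p$, a Frobenius element $\sigma_p$ that maps to a representative, and a generator $\tau_p$ of tame inertia. One more condition on these choices is imposed in the proof of Proposition~\ref{prop:osc}.

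Let $R=\OO[\cG]$, let $U$ be a finite $R$-module, and let $x\in Z^1(G_S,T\otimes U)$. We attach to $x$ a vector $\pr(x)$ of \emph{parameters} in $U$, of two kinds.

The first are the values $l_i(x(g_i))$, for fixed $g_i\in G_\Q$ and $l_i\in\operatorname{Hom}(T,\OO)$ that give a basis of the dual of $Z^1(G_\Sigma,\Tb)$. In case (b) we take the $l_i$ to be defined over $\F_0$ modulo $2$.

The second are the coordinates of $l_p(x(\tau_p))$ for $p\in S\setminus\Sigma$. Here $l_p:T\to\OO^{n_p}$ depends only on $\rb(\sigma_p)$ and induces an isomorphism $\Tb^{\sigma_p}\to\F^{n_p}$. Thus acyclic primes carry no parameters.

\begin{lem}\label{lem:par}
Let $\Sigma\subset S'\subset S$.

(i) The map $\pr$ is a bijection from $Z^1(G_{S'},\Tb)$ to the parameter vectors over $\F$ supported on $S'$.

(ii) For each $g\in G_S$ there is a matrix $m(g)$ over $R$ such that $x(g)=m(g)\pr(x)$ for all $U$ and all $x$.

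(iii) Let $U\to U'$ be a surjection with kernel $\F$, with $U$ unramified outside $S'$. Suppose that $x'\in Z^1(G_{S'},T\otimes U')$ lifts locally at every place of $S'$. Then every lift of $\pr(x')$ supported on $S'$ is the parameter vector of a lift of $x'$ on $G_{S'}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:group}(iii) and Poitou-Tate duality, the singular parts at $S'\setminus\Sigma$ of a class in $H^1(G_{S'},\Tb)$ can be prescribed freely. For the same reason, $H^2(G_{S'},\Tb)$ injects into the sum of the local groups. The first fact gives (i). The second gives a global lift in (iii), which we then adjust using (i).

The functor $U\mapsto Z^1(G_S,T\otimes U)$ is represented by a profinite $R$-module. By (i) and Nakayama's lemma, the parameters generate this module. This gives (ii).
\end{proof}

Fix an isotropic line in $H^1(\Q_2,V)$. For $w\in\Sigma$ or $w\mid d$, let $Z_w=Z^1(G_w,T_d)$, except that for $w=2$ we require the class to lie in this line. The cup product vanishes on $Z_w$; at $\infty$ this is because $H^2(\R,\OO(1))=0$. For $p\mid d$, the module $Z_p$ is described by
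\begin{equation}\label{local}
(\chi_d(\sigma_p)\rho(\sigma_p)-1)\,x(\tau_p)+2x(\sigma_p)=0 .
\end{equation}

Let $\Sel_j(d)$ be the group of cocycles in $T_d/2^j$, unramified outside $\Sigma$ and $d$, that are reductions of elements of $Z_w$ at each $w$. Let $A_j(d)$ be its image in $H^1(\Q,\Tb)$. For a class $a$ and a cell $s$, put $a_s=a(\tau_{p_s})$.

Fix finitely many topological generators of $G_w$ for each $w\in\Sigma$. The \emph{$j$-data} of $d$ are:
\begin{itemize}
\item for each non-acyclic cell $t$, the matrix $\rho(\sigma_{p_t})$ modulo $2^{j+2}$, and the action of $\sigma_{p_t}$ on $\sqrt{p_s}$ for every cell $s$;
\item the matrices $m(g)(\chi_d)$ modulo $2^j$, restricted to the parameters supported on $\Sigma$ and $d$, where $g$ is one of the fixed generators or is $\sigma_{p_t}$ or $\tau_{p_t}$ for a non-acyclic cell $t$.
\end{itemize}
A \emph{$j$-atom} is the set of $d$ in the box with given $j$-data. There are $\exp(O(jr^2))$ of them.

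By Lemma~\ref{lem:par} and induction on $j$, a vector $v$ lies in $\pr(\Sel_j(d))$ exactly when the values $m(g)(\chi_d)v$ satisfy the local conditions. These conditions are automatic at acyclic primes. So, in terms of parameters, $\Sel_j$ and $A_1\supset\dots\supset A_j$ are constant on a $j$-atom.

Fix a $j$-atom, an element $x\in\Sel_j$ with reduction $a$, and a class $b\in A_j$. Lift $\pr(x)$ to a vector $v$ modulo $2^{j+1}$, and let $\tilde x$ be the corresponding lift of $x$. Choose local lifts $x_w$ of $x$ modulo $2^{j+1}$ that come from $Z_w$. By (\ref{local}), the same choices serve for every $d$ in the atom. Define
$$\Theta(d)=\sum_w\inv_w\Big(\frac{\tilde x-x_w}{2^j}\cup b\Big)\in\F .$$
This is a value of the Cassels-Tate pairing. Acyclic primes contribute nothing and are omitted from the sum.

Suppose that $b$ lifts to $b'\in\Sel_{j+1}(d)$. Then $\sum\inv_w(\tilde x\cup b')=0$ by reciprocity, and each $x_w\cup b'$ vanishes. Thus
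\begin{equation}\label{survive}
b\in A_{j+1}(d)\quad\Longrightarrow\quad\Theta(d)=0 .
\end{equation}

The local term at $p_s$ is $e(y(\sigma_{p_s}),b_s)$ plus a term depending on $y$ only through $y(\tau_{p_s})$, where $y=(\tilde x-x_{p_s})/2^j$. The vector $y(\tau_{p_s})$ is fixed by Frobenius and is determined by its parameters, so it is constant on the atom. Hence
$$2^j\Theta(d)\equiv Q(d)+\text{constant}\pmod{2^{j+1}}$$
on the atom, where
\begin{equation}\label{Q}
Q(d)=\sum_se\big(m(\sigma_{p_s})(\chi_d)v,\tilde b_s\big)+\sum_g\varphi_g\big(m(g)(\chi_d)v\big).
\end{equation}
Here $s$ runs over the non-acyclic cells, $\tilde b_s$ lifts $b_s$, the element $g$ runs over the fixed generators, and the $\varphi_g$ are fixed linear forms. Note that $Q$ is defined on the whole box.

\begin{prop}\label{prop:osc}
Let $1\le j\le J$, and let $\omega$ be an additive character of $\F$. Assume one of the following:
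\begin{itemize}
\item[(A)] $\omega\big(e(ha_s,b_t)+e(hb_s,a_t)\big)=-1$ for some large cells $s\neq t$ and some $h\in\Gal(K/\Q)$;
\item[(B)] $a$ is a $\Tb_0$-valued cocycle generating $\cC\neq0$, and $\omega$ is non-trivial on $e(\Tb_0,b_t)$ for some large cell $t$.
\end{itemize}
Then the sum of $\omega(\Theta(d))$ over the atom, divided by the size of the box, is negligible, uniformly in all the choices.
\end{prop}

\begin{proof}
Single out $j$ cube cells and fix the primes in all other cells. Cube cells index no row or column that occurs in the $j$-data or in (\ref{Q}). So $Q$ and each matrix entry in the $j$-data have the form $\mu(\chi_d)$ with $\mu\in R$.

Take primes $q_i\neq q_i'$ in the $i$th cube cell. Let $L$ be generated by the $\sqrt{q_iq_i'}$, let $G'=\Gal(L/\Q)$, and let $g_*\in G'$ change the sign of every $\sqrt{q_iq_i'}$. Write $[\,\cdot\,]$ for the coefficient of $g_*$ after projection to $\F[G']$. The alternating sum of $\mu(\chi_d)$ over the resulting $2^j$ values of $d$ is congruent to $2^j[\mu]$ modulo $2^{j+1}$.

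Write the indicator of the conditions on matrix entries as an average of additive characters. By the last remark, each of these characters has trivial alternating product. Among the remaining conditions, discard those that do not involve the $j$ cube cells, since they are now constant.

Apply the Cauchy-Schwarz inequality once in each cube cell, and then H\"older's inequality in the other cells. The terms with some $q_i=q_i'$ are negligible, and so is the $2^j$th root of any negligible quantity. It is therefore enough to show that, for fixed $q_i,q_i'$, the mean of $\mathbf 1\cdot\omega(\Phi)$ over the other primes is negligible. Here
$$\Phi=\sum_se\big([m(\sigma_{p_s})]\pr(a),b_s\big)+\sum_g\varphi_g\big([m(g)]\pr(a)\big).$$
The indicator $\mathbf 1$ prescribes the splitting of each non-acyclic $p_s$ in $\Q(\sqrt{q_i})$, and the same splitting in $\Q(\sqrt{q_i'})$. In particular, these $p_s$ split in $L$.

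Suppose that $p$ splits in $L$ and that $\alpha\in\Tb^{\sigma_p}$. Repeated use of Lemma~\ref{lem:par}(iii) gives a cocycle $x_{p,\alpha}$ in $\Tb\otimes\F[G']$ with $x_{p,\alpha}(\tau_p)=\alpha\otimes1$ and all parameters away from $p$ equal to zero. It is unramified outside $\Sigma$, $p$ and the $q_i,q_i'$. There are no local obstructions, because $L$ is split at $\Sigma$ and at $p$, and the $q_i,q_i'$ are acyclic.

\medskip\noindent\emph{Case (A).} Fix all primes except $p=p_s$ and $p'=p_t$. By Lemma~\ref{lem:par}(ii), the terms of $\Phi$ that involve both are
$$e([x_{p,a_s}(\sigma_{p'})],b_t)+e([x_{p',a_t}(\sigma_p)],b_s).$$
Apply global reciprocity to $x_{p',a_t}\cup x_{p,b_s}$, with coefficients in $\F[G']$. It turns the second term into $e([x_{p,b_s}(\sigma_{p'})],a_t)$ plus a function of the local classes of the two cocycles at $\Sigma$. These classes take $\exp(O(2^j))$ values, and we split the sum accordingly.

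Let $E\subset KL$ be the fixed field of $(\rb(\sigma_{p'}),1)$. We are left with sums $\sum\alpha_p\beta_{p'}\eta_p(\sigma_{p'})$ with bounded coefficients, where
$$\eta_p(g)=\omega\big(e([x_{p,a_s}(g)],b_t)+e([x_{p,b_s}(g)],a_t)\big).$$
This is a character of $G_E$, since $a_t$ and $b_t$ are fixed by $\sigma_{p'}$. By (A), it takes the value $-1$ on the conjugate of $\tau_p$ by $(h,g_*)$. So it is ramified above $p$, and Lemma~\ref{lem:bil} applies.

\medskip\noindent\emph{Case (B).} Now every $a_s$ is zero. Let $x_a$ be the cocycle in $\Tb\otimes\F[G']$ with the same parameters as $a$. It can be constructed over $\F_0$. The only term of $\Phi$ that involves $p_t$ gives $\eta(\sigma_{p_t})$, where $\eta(g)=\omega(e([x_a(g)],b_t))$. This is again a character of $G_E$.

The class of $x_a$ is not inflated from $\Gal(K/\Q)\times G'$. Otherwise, by Shapiro's lemma, its augmentation $a$ would be a corestriction from $\Gal(K/\Q)$, and hence zero.

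Let $L'$ be generated by $K'$ and all the $\sqrt{q_i},\sqrt{q_i'}$. It is a central extension of $KL$, so $x_a(G_{L'})$ is a non-zero submodule of $\Tb_0\otimes_{\F_2}\F_2[G']$. Such a submodule contains $\Tb_0\otimes\sum_{g\in G'}g$, and it has no trivial quotient. Thus the restriction of $\eta$ to $G_{L'}$ is non-trivial and is not invariant under $\Gal(L'/\Q)$.

Lemma~\ref{lem:prime} now gives the required cancellation, but only after averaging over the permitted choices of $G_p$. To remove the average, make these choices independently at random. The character $\eta$ does not depend on them.

By Chebyshev's inequality, a sum over a cell $I$ differs from its expectation by more than $|I|^{3/4}$ with probability at most $|I|^{-1/2}$. There are at most $\exp(\cL^{2\delta})$ possibilities for the cell, the $q_i,q_i'$, the splitting conditions, $a$, $b_t$ and $\omega$. Since the cell is large, one system of choices works for all of them, and we use that system.
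\end{proof}

Call $d$ \emph{regular} if every class in $A_1(d)\setminus\cC$ is ramified in at least two large cells. This property is constant on atoms.

\begin{lem}\label{lem:reg}
In a good box, $d$ is regular with probability $1-o(1)$.
\end{lem}

\begin{proof}
Fix the primes in the cells that are not large. There are $O(|\F|^{8\delta r})$ cocycles $x_0$ in $\Tb$ unramified outside $\Sigma$ and these primes. By (\ref{local}), a class of $A_1(d)$ that is unramified in a test cell $t$ vanishes at $\sigma_{p_t}$.

Suppose that the class of $x_0$ is not in $\cC$. Then $x_0$ is non-zero on $G_{K'}$, and its image has no trivial quotient. By Lemma~\ref{lem:prime}, $x_0(\sigma_{p_t})=0$ has probability at most $2/3$, independently for the different test cells.

Next consider $x=x_0+x_{p_s,\alpha}$, with $s$ large, $\alpha\neq0$ and $G'$ trivial. Choose a character $\omega$ of $\Tb$ with $\omega(\alpha)=-1$, and expand
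$$\prod_t\tfrac12\big(1+\omega(x(\sigma_{p_t}))\big)$$
over the test cells $t\ne s$. Each non-constant term has negligible mean, by Lemma~\ref{lem:bil} applied to $s$ and one cell $t$ that occurs in it. So $x$ gives a class of $A_1(d)$ with probability $O(2^{-c_0r})$.

The total probability of failure is $O(r|\F|^{8\delta r}(2/3)^{c_0r})=o(1)$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{thm:coh}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
The dimension is at least one by the Euler characteristic formula. By reciprocity, the image of $H^1(G_S,V_d)$ in the quadratic plane $H^1(\Q_2,V)$ is isotropic, so it lies in one of the two isotropic lines. If the dimension is at least two, then for that line $\dim A_j(d)\ge2$ for all $j$. It is therefore enough to show that, for either line and any good box,
$$\Pr(d\text{ is regular and }\dim A_J(d)\ge2)=o(1).$$

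Consider a regular $j$-atom, and put $n=\dim A_j$. Below we suppress the errors coming from Proposition~\ref{prop:osc}. Their total over all atoms and all $a,b$ is negligible.

Suppose that $a,b\in A_j$ are independent modulo $\cC$. We claim that $a_s\otimes b_t\neq b_s\otimes a_t$ for some large cells $s\neq t$. If not, choose large cells $s\ne t$ with $b_s,b_t\neq0$. Then $a_s=cb_s$ for a scalar $c$, and hence $a_{t'}=cb_{t'}$ for every large $t'$. This contradicts regularity.

By Burnside's theorem, it follows that for $b\in A_j\setminus\cC$ the linear map
$$a\longmapsto\big(e(ha_s,b_t)+e(hb_s,a_t)\big)_{s\neq t,\,h}$$
has kernel contained in $\F b+\cC$. So it has rank at least $n-2$. For a fixed non-trivial $\omega$, condition (A) then holds for all but a proportion $2^{2-n}$ of the $a\in A_j$.

Choose the lifts that define $\Theta$ on a basis of $A_j$ and extend linearly. Average $\omega(\Theta)$ over $a$ and use (\ref{survive}). We find that $b$ lies in $A_{j+1}$ with conditional probability at most $2^{2-n}$.

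Let $E_j$ be the mean over the box of $|A_j(d)|$, counted for regular $d$ only, and put $\theta=1-1/[\F:\F_2]$. Jensen's inequality gives
$$E_{j+1}\le|\F|+4E_j^{\theta}+o(1).$$
Since $E_1\le e^{O(r)}$, we get $E_j=O(1)$ for $J/2\le j\le J$.

Now suppose $n\geq2$. If $A_j$ contains two classes that are independent modulo $\cC$, then (A) holds for them and some $\omega$. Otherwise $A_j=\cC\oplus\F b$, and (B) holds for some $\omega$. In both cases, $\dim A_{j+1}<n$ with conditional probability at least $1/2$.

Sum the expected decreases in dimension over $J/2\le j<J$. This gives
$$J\cdot\Pr(d\text{ is regular and }\dim A_J(d)\geq2)=O(1),$$
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite[Theorem~B]{FH}, we may change $D_0$ within its local square classes so that $L(f\otimes\chi_{D_0},k/2)\neq0$. Replace $f$ by this twist, which still satisfies (*). Enlarge $\Sigma$ to contain the given places and the primes dividing $D_0$. It suffices to find $\gg X$ admissible $d\le X$ with $L(f\otimes\chi_d,k/2)\ne0$.

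Let $u$ be as in Proposition~\ref{prop:u}. By Lemma~\ref{lem:count}, there are $\gg X$ admissible $d\le X$ with $u(\chi_d)\neq0$. By Theorem~\ref{thm:coh}, all but $o(X)$ of them have $\dim H^1(G_S,V_d)=1$, and hence $z(\chi_d)\neq0$. Proposition~\ref{prop:par} completes the proof.
\end{proof}

\section{Appendix: character sums and a counting lemma}\label{sec:app}

We keep the notation of Section~\ref{sec:coh}. Recall that a field of degree $n$, unramified outside the primes dividing $m$, has discriminant at most $(nm)^n$. The first lemma is a large sieve estimate of a familiar kind; compare \cite[\S5]{Sm1}.

\begin{lem}\label{lem:bil}
Let $I,I'$ be distinct large cells, and let $E$ be a number field of degree $n=\cL^{o(1)}$. Suppose that $E$ is unramified outside the divisors of an integer $m\le\exp(\cL^{2\delta})$. For $p\in I$, let $\eta_p$ be a quadratic character of $G_E$ that is unramified outside $mp$ and ramified above $p$. For $p'\in I'$, let $\mathfrak p'$ be a prime of $E$ of norm $p'$. If $|\alpha_p|,|\beta_{p'}|\le1$, then
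$$\frac1{|I||I'|}\sum_{p,p'}\alpha_p\beta_{p'}\eta_p(\mathfrak p')$$
is negligible. Here $\eta_p$ and $\mathfrak p'$ need only be defined where the coefficients are non-zero.
\end{lem}

\begin{proof}
Let the cells start at $y$ and $y'$, and let $W$ denote the double sum. Put $w=\lceil Cn(1+\log y/\log y')\rceil$ with $C$ large, and put $Z=(2y')^w$.

For $p\ne q$ in $I$, the character $\eta_p\eta_q$ is non-trivial. The convexity bound on the critical line gives
$$\sum_{\mathfrak a}\eta_p\eta_q(\mathfrak a)e^{-N\mathfrak a/Z}\ll Z^{1/2}y^{O(n)}\ll Z/y .$$
For $p=q$, the sum is $O(Z(2\log Z)^n)$.

Apply H\"older's inequality in $p$ with exponent $2w$. The $w$th power of the inner sum is a sum over ideals of norm at most $Z$, whose coefficients have square sum at most $w!\,|I'|^w$. By duality,
$$|W|^{2w}\ll|I|^{2w-1}\,w!\,|I'|^w\,Z(2\log Z)^n .$$
Since $Z\le(\cL^2|I'|)^w$, we obtain $|W|\ll|I||I'|\,\cL^{O(1)}y^{-1/2w}$. Finally, $(\log y)/w\ge\cL^{3\delta-o(1)}$.
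\end{proof}

\begin{lem}\label{lem:prime}
Fix $c>0$. Let $L'/\Q$ be Galois of degree $\cL^{o(1)}$, and let $E$ be the fixed field of an element $\sigma$ of its group. Let $\eta$ be a quadratic character of $G_E$ whose restriction to $G_{L'}$ is not invariant under $\Gal(L'/\Q)$. Suppose that the primes ramified in $L'$ or for $\eta$ have product at most $\exp(\cL^c)$. If $\cL^{5c/2}\le\log x\le2\cL$, then
$$\sum_{N\mathfrak p\le x,\ \mathrm{Fr}_{\mathfrak p}=\sigma}\eta(\mathfrak p)\ll x\exp(-\cL^c),$$
where $\mathfrak p$ runs over the primes of $E$.
\end{lem}

We used this with $c=1.1\delta$ in Proposition~\ref{prop:osc}, and with $c=4\delta$ in Lemma~\ref{lem:reg}.

\begin{proof}
Detect $\sigma$ by the characters $\chi$ of the cyclic group $\Gal(L'/E)$, and apply the prime number theorem \cite[Theorem~5.13]{IK} to each $\eta\chi$. Only an exceptional zero needs attention.

A real zero of $L(s,\eta\chi)$ is a zero of the $L$-function of $\eta|_{L'}$. It is then also a zero of the $L$-function of a conjugate character different from $\eta|_{L'}$. So it is a multiple zero of the zeta function of a biquadratic extension of $L'$. If this extension has discriminant $d'$, the zero is at distance $\gg1/\log|d'|\geq\cL^{-c-o(1)}$ from $1$. This suffices.
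\end{proof}

\begin{lem}\label{lem:count}
For every $H\ge2$ there is $c>0$ such that the following holds for all large $X$. If $u\in\OO[\cG]$ and $u(1)\not\equiv0\pmod{2^H}$, then $u(\chi_d)\not\equiv0\pmod{2^H}$ for at least $cX$ admissible $d\le X$.
\end{lem}

\begin{proof}
Write $u(d)$ for $u(\chi_d)$ modulo $2^H$. All $H$-fold differences of this function on the character group of $\cG$ vanish. On any subgroup it is therefore a non-zero multilinear polynomial of degree less than $H$ in the coordinates. So it is non-zero on a proportion at least $2^{-H}$ of the subgroup.

We first choose the small primes. Let $\eta>0$ be small. Form a random set containing each prime $p\le X^\eta$ outside $\Sigma$ with probability $2/(p+1)$, independently. Let $B$ be the product of a uniformly chosen subset of this set. Each possible value of $B$ then has probability $B^{-1}\prod_p(1+1/p)^{-1}$.

The admissible subsets form a subgroup of bounded index. So $B$ is admissible with $u(B)\ne0$ with probability bounded below independently of $\eta$. By Markov's inequality, $B>\sqrt X$ has probability $O(\eta)$. Fixing $\eta$ small enough, we get
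\begin{equation}\label{small}
\sum_B1/B\gg\log X,
\end{equation}
where the sum is over admissible $B\le\sqrt X$ with $u(B)\ne0$ and all prime factors at most $X^\eta$.

We next choose the large primes. Fix such a $B$, and put $Y=X/B$ and $n=2^{2H}$. Let $A$ be the largest multiple of $n$ with $2^{A+nH}\le Y$, and put $\alpha=A/(nH)$. Let $I_a$ be the set of primes congruent to $1$ modulo $N'$ in $(2^a,2^{a+1}]$.

For each $i\le2n-1$, choose uniformly a row of integers $a_{i1},\dots,a_{iH}$ in $[\alpha/2,3\alpha/2]$ with sum $A/n$. Then choose uniform primes $p_{ij}\in I_{a_{ij}}$. For a set $\mathcal I$ of rows, let $P_{\mathcal I}$ be the product of their primes.

The function $\mathcal I\mapsto u(BP_{\mathcal I})$ is a polynomial of degree less than $H$. The binomial coefficient $\binom{2n-1-i}{n-i}$ is odd for $i=0$ and is divisible by $2^H$ for $0<i<H$. Hence, as in the Erd\H os-Ginzburg-Ziv theorem,
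$$\sum_{|\mathcal I|=n}u(BP_{\mathcal I})=\binom{2n-1}{n}u(B)\neq0 .$$

For each $\mathcal I$ of size $n$ and each column $j$, add to $(a_{ij})_{i\in\mathcal I}$ a uniformly chosen integer vector with sum zero and entries at most $\alpha/4$ in absolute value. Choose new primes $p'_{ij}$ for the new exponents. For a non-empty set $\mathcal J$ of columns, let $P_{\mathcal I,\mathcal J}$ be obtained from $P_{\mathcal I}$ by using the new primes in these columns. An $H$-fold difference vanishes, so $u(BP_{\mathcal I,\mathcal J})\neq0$ for at least one of the boundedly many pairs $(\mathcal I,\mathcal J)$. All the primes are distinct with probability $1-o(1)$.

Fix the shifts in all but one column of $\mathcal J$. The final array of exponents then determines the original rows, through their sums, and hence also the remaining shift. So each array of exponents has probability $O(A^{1-nH})$. Each value of $P_{\mathcal I,\mathcal J}$ therefore has probability $O(A/2^A)$.

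It follows that there are $\gg Y/\log Y$ admissible $P\le Y$ with $u(BP)\neq0$ and all prime factors greater than $Y^{1/(5nH)}$. We may assume $\eta<1/(10nH)$, so that the products $BP$ are squarefree and distinct. Summing over $B$ by (\ref{small}) proves the lemma.
\end{proof}

\begin{thebibliography}{BFM}
\bibitem[BFM]{BFM} A.~Bartel, S.~Frengley and A.~Morgan, \emph{On 2-Selmer distributions for abelian varieties with extra endomorphisms}, arXiv:2612.02246.
\bibitem[BT]{BT} A.~Burungale and Y.~Tian, \emph{A rank-zero 2-converse to the Gross--Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field}, arXiv:2611.11566.
\bibitem[CPS]{CPS} E.~Cline, B.~Parshall and L.~Scott, \emph{Cohomology of finite groups of Lie type, I}, Publ. Math. IH\'ES 45 (1975).
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
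\bibitem[Go]{Go} D.~Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, Lecture Notes in Math. 751, Springer, 1979.
\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[Ja]{Ja} K.~James, \emph{$L$-series with nonzero central critical value}, J. Amer. Math. Soc. 11 (1998).
\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[Ko]{Ko} W.~Kohnen, \emph{On the proportion of quadratic character twists of $L$-functions attached to cusp forms not vanishing at the central point}, J. reine angew. Math. 508 (1999).
\bibitem[KoL]{KoL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich-Tate group and the group of rational points for some modular abelian varieties}, Algebra i Analiz 1 (1989).
\bibitem[KrL]{KrL} D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma 7 (2019).
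\bibitem[MT]{MT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[On]{On} K.~Ono, \emph{Nonvanishing of quadratic twists of modular $L$-functions and applications to elliptic curves}, J. reine angew. Math. 533 (2001).
\bibitem[OS]{OS} K.~Ono and C.~Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998).
\bibitem[OA]{OA} OpenAI, \emph{Goldfeld's analytic density conjecture and the 2-converse for elliptic curves}, preprint, github.com/openai/math, 2026.
\bibitem[Ri]{Ri} K.~Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985).
\bibitem[Ru]{Ru} K.~Rubin, \emph{Euler systems}, Ann. of Math. Studies 147, Princeton, 2000.
\bibitem[Sm1]{Sm1} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674, arXiv:2207.05143.
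\bibitem[Sm2]{Sm2} A.~Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.
\bibitem[Va]{Va} V.~Vatsal, \emph{Canonical periods and congruence formulae}, Duke Math. J. 98 (1999).
\end{thebibliography}

\end{document}
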